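# Homotopy invariance of unstable K₂ for all Chevalley groups of rank at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Horrocks theorem for Steinberg groups of every irreducible root system Φ of rank at least 3, over every commutative ring. We deduce that $K_2(\Phi,R[t])=K_2(\Phi,R)$ when $R$ is a regular ring containing a field, or is smooth over a Dedekind domain. This settles the $K_2$-analogue of Serre's problem in all ranks at least 3. The rank bound is sharp.

## 1. Introduction

Rings are commutative with 1. Fix a reduced irreducible root system $\Phi$ of rank $\ell\ge3$. Let $G$ be the simply connected Chevalley group scheme of type $\Phi$, with split maximal torus $T$. The Steinberg group $\mathrm{St}(R)$ is generated by elements $x_\alpha(r)$, subject to additivity in $r$ and the Chevalley commutator formula for non-opposite roots. The image and kernel of $\mathrm{St}(R)\to G(R)$ are denoted $E(R)$ and $K_2(R)$. Put $NK(R)=\ker(K_2(R[t])\to K_2(R))$, where $t\mapsto0$.

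The $K_2$-analogue of Serre's problem asks whether $K_2(k[t_1,\dots,t_n])=K_2(k)$ for a field $k$. More generally, one asks whether $NK(R)=1$ for every regular ring $R$ containing a field.

### Previous results

- Rehmann [R] proved $NK(k)=1$ for fields.
- Tulenbaev [T] proved the Horrocks theorem and solved the problem for polynomial rings in type $A_\ell$, $\ell\ge4$.
- Wendt [W] showed that homotopy invariance fails in rank 2.
- Lavrenov and Sinchuk [LaS] proved the Horrocks theorem in type $D_\ell$, $\ell\ge7$, when 2 is invertible.
- Lavrenov, Sinchuk and Voronetsky [LSV2] treated regular rings containing a field in the cases covered by [T] and [LaS]. They stated the expectation that the result holds for all $\Phi$ of rank at least 3, in every characteristic.
- The best result I know is Sinchuk's [S]. For **simply laced $\Phi$ containing $A_4$ and different from $E_8$**, he proved a Horrocks theorem, homotopy invariance for regular rings containing a field, and $K_2(D[t_1,\dots,t_n])=K_2(D)$ for Dedekind domains $D$.

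Related results over Laurent polynomial rings, in simply laced types, appear in [St].

### New results

The following hold for every $\Phi$ of rank at least 3.

**Theorem A (Horrocks theorem).** *Let $R$ be any ring.*

1. *If $g^+\in\mathrm{St}(R[t])$ and $g^-\in\mathrm{St}(R[t^{-1}])$ have the same image in $\mathrm{St}(R[t^{\pm1}])$, then both come from one element of $\mathrm{St}(R)$.*
2. *For monic $f\in R[t]$, the map $\mathrm{St}(R[t])\to\mathrm{St}(R[t]_f)$ is injective.*

**Theorem B.** *Let $R$ be a filtered colimit of smooth algebras over a field or a Dedekind domain, or let $R$ be an unramified regular ring. Then $K_2(R[t_1,\dots,t_n])=K_2(R)$ for all $n$.*

Here *unramified* means that each local ring $(R_{\mathfrak m},\mathfrak m)$ contains a field or has residue characteristic $p\notin\mathfrak m^2$.

**Corollary C.**

1. *The groups $G(\mathbb Z[t_1,\dots,t_n])$ and $G(\mathbb F_q[t_1,\dots,t_n])$ are finitely presented. The latter equals $\mathrm{St}(\mathbb F_q[t_1,\dots,t_n])$.*
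2. *If $A$ is a semilocal regular domain containing a field, then $K_2(A)\to K_2(\operatorname{Frac}A)$ is injective.*

The types not covered by [S] are $A_3$, $D_4$, $E_8$, $F_4$, and all $B_\ell$ and $C_\ell$ with $\ell\geq 3$. In mixed characteristic, Theorem B also passes from polynomial algebras to all smooth algebras. The proof is uniform in $\Phi$ and puts no condition on residue fields.

### Method

Loday and Stein [LoS] construct a homomorphism out of a Steinberg group as follows. They define root elements in a standard position and transport them by braids. Their Pure Braid Lemma shows that this transport has no monodromy. Each Steinberg relation can then be checked in a convenient rank-two position.

We apply this idea to the affine root system, with paths in the apartment in place of braids. To each facet other than a vertex we attach a chart, and we show that transport between charts has no monodromy. An affine root element acts by an explicit formula in the charts on its wall. A Steinberg relation is checked where two walls meet.

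The resulting action of $\mathrm{St}(R[t^{\pm1}])$ gives a central extension of $E(R[t^{\pm1}])$ that detects $NK(R)$ up to substitutions $t\mapsto t^n$. Minuscule weights, which are used in [S] and do not exist in $E_8$, play no role.

The reduction of affine Steinberg relations to rank two is due to Allcock [A]. The double ring in §5 is the device of Keune and Loday for relative $K_2$. The reductions in §3 and §7 follow Quillen, Lindel, Tulenbaev and [LSV2].

## 2. Notation and results used

Let $V$ be the real span of the coroots. An *affine root* is a function $a=\alpha+n$ on $V$, with *gradient* $\alpha\in\Phi$ and $n\in\mathbb Z$. Put $x_a(r)=x_\alpha(rt^n)$ and $s=t^{-1}$.

The walls $a=0$ divide $V$ into facets. Write $\sigma\le\tau$ if $\sigma\subset\bar\tau$. Fix an alcove $C$ having $0$ as a vertex.

We use three known results.

**(I1) Centrality** [LSV1]. For every ring $R$, the group $K_2(R)$ is central in the perfect group $\mathrm{St}(R)$.

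**(I2) Action on Steinberg pro-groups.** Let $h\in B$. Let $B^{(n)}$ be the nonunital ring with additive group $B$ and product $(b,b')\mapsto h^nbb'$. Multiplication by $h$ gives homomorphisms $B^{(n+1)}\to B^{(n)}$. Define $\mathrm{St}(B^{(n)})$ by the usual presentation. Then $\mathrm{St}(B_h)$ acts on the pro-group $(\mathrm{St}(B^{(n)}))_n$, and $x_\alpha(c)$ acts on the root subgroups $x_\beta$, $\beta\ne-\alpha$, by the commutator formula.

See [LSV1] for types other than $B_\ell,C_\ell$. For all types see Voronetsky [V1], and also [V2, §§5–6].

**(I3) Laurent polynomials over a field $k$.**

- (a) $G(k[t^{\pm1}])$ has an affine Tits system. Its building is contractible and contains $V$, and $\bar C$ is a strict fundamental domain. The stabilizer of a facet $\sigma\subset V$ is generated by $T(k)$ and the $x_a(k)$ with $a\le0$ on $\sigma$. See [M], [AB].
- (b) The subgroup generated by the $x_a(k)$ with $a>0$ on $C$ is presented by additivity and the commutator formulas for pairs with non-opposite gradients. This is a theorem of Tits [AB, Theorem 8.85].
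- (c) $K_2(k[t^{\pm1}])$ is generated by Steinberg symbols of units [H].

## 3. Localization and patching

Every root $\beta$ lies in a plane that meets $\Phi$ in a system of type $A_2$ or $B_2$. Let $\delta$ be one of the two roots adjacent to $\beta$ in such a plane. Put $\varepsilon=s_\delta\beta=\beta-j\delta$, so that $j\in\{1,2\}$. Then

$$[x_\delta(u),x_\varepsilon(v)]=x_\beta(\pm u^jv)\,x'. \tag{1}$$

In $A_2$ we have $x'=1$. In $B_2$ we have $x'=x_{\delta+\varepsilon}(\pm uv)$ if $\beta$ is long, and $x'=x_{\delta+2\varepsilon}(\pm uv^2)$ if $\beta$ is short.

For an ideal $I\subset A$, let $\mathrm{St}(A,I)=\ker(\mathrm{St}(A)\to\mathrm{St}(A/I))$. This is the normal closure of the $x_\alpha(I)$. Put
$$z_\beta(m,f)=x_{-\beta}(f)\,x_\beta(m)\,x_{-\beta}(-f).$$
The next lemma is standard.

**Lemma 1.** *Let $m\in I$ and $f\in A$.*

- (a) *If $\gamma\ne\pm\beta$, conjugation by $x_\gamma(p)$ multiplies $z_\beta(m,f)$ by a product of elements of groups $x_\eta(I)$. Here $\eta$ lies in the plane of $\beta,\gamma$, strictly on the same side of $\mathbb R\beta$ as $\gamma$.*
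- (b) *The elements $z_\beta(m,f)$ generate $\mathrm{St}(A,I)$.*
- (c) *$z_\beta(u^2v,f)$ is a product of root elements whose coefficients are universal polynomials in the ideal $(u,v)\subset\mathbb Z[u,v,f]$.*

*Proof.* (a) The roots $\eta$ generate a unipotent group normalized by $x_{\pm\beta}(A)$. The commutator lies in this group and is trivial modulo $I$.

(b) We show that the subgroup generated by these elements is normal. By (a), only the conjugation of $z_\beta$ by $x_\beta(p)$ needs attention. Let $\Xi$ be the set of roots other than $\beta$ that occur in (1). Then $x_\beta(p)$ is a product of elements of $x_\eta(A)$, $\eta\in\Xi$. By (a), these normalize the group generated by all $z_\beta$, all $z_{-\eta}$ with $\eta\in\Xi$, and all $x_\gamma(I)$.

(c) Rewrite $x_\beta(u^2v)$ using (1) and conjugate each factor. ∎

**Lemma 2.** *Let $h\in B$ and let $Y$ be a finite set of variables.*

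- (a) *If $g\in\mathrm{St}(B_h[Y])$ and $g(0)=1$, then for large $n$ the element $g(h^nY)$ lifts to some $g'\in\mathrm{St}(B[Y])$ with $g'(0)=1$.*
- (b) *If $g\in\mathrm{St}(B[Y])$, $g(0)=1$, and $g$ becomes trivial over $B_h[Y]$, then $g(h^nY)=1$ for large $n$.*
- (c) *If $g\in\mathrm{St}(B[t])$, $g(0)=1$, and $g$ becomes trivial over $B_{\mathfrak m}[t]$ for all maximal ideals $\mathfrak m$, then $g=1$.*

*Proof.* (a) By Lemma 1(b), assume $g=z_\beta(m(Y),f(Y))$ with $m(0)=0$. Apply Lemma 1(c) with $u=h^i$ and $v=h^{-2i}m(h^nY)$, where $n\gg i\gg0$. All coefficients then come from $B[Y]$. Divide the resulting lift by its value at $0$.

(b) Replacing $B$ by $B[Y]$ and $g$ by $g(XY)$, and later setting $X=1$, we may assume there is one variable. Put $I=YB_h[Y]$ and $B'=B\ltimes I$. The ring $B'$ is the colimit of copies of $B[Y]$ along $Y\mapsto hY$. So we must show that $g$ is trivial in $\mathrm{St}(B')$.

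By (I2), $\mathrm{St}(B_h)$ acts on $\Lambda=\varprojlim\mathrm{St}(B'^{(n)})$. For $i\in I$, the elements $x_\alpha(i/h^n)$ define an element $x_\alpha(i)\in\Lambda$. The commutator formulas give a homomorphism
$$\varphi:\mathrm{St}(B_h[Y])\to\Lambda\rtimes\mathrm{St}(B_h),\qquad x_\alpha(i+b)\mapsto x_\alpha(i)x_\alpha(b).$$

The projection $p:\Lambda\to\mathrm{St}(B')$ is $\mathrm{St}(B)$-equivariant. Indeed, the action of $x_\alpha(b)$ agrees with conjugation on the root subgroups $x_\beta$, $\beta\ne-\alpha$. By (1), these generate a subgroup of $\mathrm{St}(B'^{(n)})$ containing the image of $\mathrm{St}(B'^{(3n)})$.

Now $g$ is a product of $\mathrm{St}(B)$-conjugates of elements of $x_\alpha(YB[Y])$. Hence its image in $\mathrm{St}(B')$ is $p(\varphi(g))=1$.

(c) The elements $c\in B$ with $g(t+cY)=g(t)$ form an ideal. By (b), applied to $g(t+Y)g(t)^{-1}$, this ideal lies in no maximal ideal. Take $c=1$ and $t=0$. ∎

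**Lemma 3 (patching).** *Let $B\to A$ be a homomorphism. Let $h\in B$ be a nonzerodivisor in both rings, with $B/hB\cong A/hA$. If $u\in\mathrm{St}(B_h)$ and $v\in\mathrm{St}(A)$ agree in $\mathrm{St}(A_h)$, then some element of $\mathrm{St}(B)$ maps to both.*

*Proof.* Let $\mathcal X$ be the quotient of $\mathrm{St}(B_h)\times\mathrm{St}(A)$ by $(ug,v)\sim(u,gv)$ for $g\in\mathrm{St}(B)$. We construct an action of $\mathrm{St}(A_h)$ on $\mathcal X$.

Call $\gamma\in\mathrm{St}(B[Y])$ a *lift of level $n$* for $(u,\alpha)$ if it maps to $u^{-1}x_\alpha(h^nY)u$ and satisfies $\gamma(Y+Y')=\gamma(Y)\gamma(Y')$. The substitution $Y\mapsto hY$ raises the level. By Lemma 2, lifts exist, and any two agree after their levels are raised.

We have $B_h/h^nB\cong A_h/h^nA$. So each $c\in A_h$ can be written $b+h^na$ with $b\in B_h$ and $a\in A$. The pair $(b,a)$ is unique up to replacing it by $(b+h^ne,a-e)$ with $e\in B$. It follows that
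$$T_\alpha(c)[u,v]=[x_\alpha(b)u,\ \gamma(a)v]$$
is independent of all choices.

Write a defining relator as $\prod_{i=1}^rx_{\alpha_i}(f_i(c))$, where $c\in A_h^2$ and the $f_i$ are integer polynomials. Fix $u$ and $c$, and choose $k$ with $h^kc\in A^2$. Let $X$ and $Y$ be pairs of variables, and put
$$u_i=\prod_{i'>i}x_{\alpha_{i'}}(f_{i'}(X/h^k))\cdot u .$$
Then $u_0=u_r=u$. Choose lifts $\gamma_i$ for $(u_i,\alpha_i)$ over $B[X]$, of a common level $n$. For large $m$,
$$f_i(X/h^k+h^mY)=f_i(X/h^k)+h^ne_i,$$
where $e_i\in B[X,Y]$ vanishes at $Y=0$.

The element $\Gamma=\gamma_1(e_1)\cdots\gamma_r(e_r)$ is trivial at $Y=0$. Over $B_h[X,Y]$ it equals $u^{-1}\prod_i x_{\alpha_i}(f_i(X/h^k+h^mY))\,u=1$. By Lemma 2(b), $\Gamma=1$ after enlarging $m$.

Now write $c=x/h^k+h^my$ with $x\in B^2$ and $y\in A^2$. Then $\prod_iT_{\alpha_i}(f_i(c))$ sends $[u,v]$ to $[u,\Gamma(x,y)v]=[u,v]$. So the action exists.

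It satisfies $u\cdot[1,1]=[u,1]$ and $v\cdot[1,1]=[1,v]$. The hypothesis therefore gives $[u,1]=[1,v]$, which is the assertion. ∎

## 4. Charts and transport

In §§4–6, $R$ is local, with maximal ideal $\mathfrak m$ and residue field $k$. Put $S=\mathrm{St}(R[t^{\pm1}])$ and $E=E(R[t^{\pm1}])$. For a group $H$ mapping to $G(R[t^{\pm1}])$, write $H(\mathfrak m)$ for the kernel of $H\to G(k[t^{\pm1}])$.

We allow real powers of $t$. Put
$$\mathcal O=R[t^q:q\in\mathbb R_{\ge0}],\qquad N=K_2(\mathcal O).$$
For $\xi\in V$, let $\theta_\xi$ be conjugation by $t^\xi\in T(R[t^{\mathbb R}])$. Thus $\theta_\xi(x_a(r))=x_\alpha(rt^{a(\xi)})$.

For $\sigma\le\tau$, let $X_{\sigma\tau}$ be the unipotent group generated by the $x_a(R)$ with $a=0$ on $\sigma$ and $a>0$ on $\tau$.

### The negative groups

Let $P_\xi$ be the group of all $g\in G(R[t^{\pm1}])$ such that $\theta_\xi(g)$ involves only exponents $\le0$. In a faithful representation with a weight basis, this is a system of linear inequalities in $\xi$. So $\{\xi:g\in P_\xi\}$ is closed and convex.

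Over a field, $P_\xi$ is the stabilizer in (I3a) of the facet of $\xi$. Indeed, it contains that stabilizer. Any strictly larger subgroup is parabolic, and so contains some $x_a(1)$ with $a(\xi)>0$.

**Lemma 4.** *The group $P_\xi$ depends only on the facet $\sigma$ of $\xi$; call it $P_\sigma$. It is generated by $P_\sigma(\mathfrak m)$, $T(R)$ and the $x_a(R)$ with $a\le0$ on $\sigma$. If $\sigma\le\tau$, then $P_\tau\subset P_\sigma$, and multiplication*
$$X_{\sigma\tau}(\mathfrak m)\times P_\tau(\mathfrak m)\to P_\sigma(\mathfrak m)$$
*is bijective.*

*Proof.* The statement about generators follows from the field case.

Choose any system of positive roots. The big cell of $G$ is the locus where the principal generalized minors are invertible. These minors are $\theta_\xi$-invariant. On $g\in P_\xi(\mathfrak m)$ they therefore take values in $1+\mathfrak m[s]\subset R[[s]]^\times$. So over $R((s))$ we have, for any ordering within each product,
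$$g=\prod_{\alpha>0}x_\alpha(g_\alpha)\cdot h\cdot\prod_{\alpha<0}x_\alpha(g_\alpha).$$
All factors are trivial modulo $\mathfrak m$, and $h\in T(R[[s]])$.

The coordinates on the big cell are polynomials in the matrix entries and the inverses of the minors. Applying this to $\theta_\xi(g)$ gives $\deg_tg_\alpha+\alpha(\xi)\le0$. Conversely, an element of $G(R[t^{\pm1}])$ with such a factorization lies in $P_\xi(\mathfrak m)$. These conditions depend only on the facet of $\xi$, and hence so does $P_\xi$.

Let $\sigma\le\tau$. The inclusion $P_\tau\subset P_\sigma$ follows from closedness. Choose a positive system containing the gradients of the roots of $X_{\sigma\tau}$, and put these first. By the commutator formula, the product of these first factors is $nn'$, where $n\in X_{\sigma\tau}(\mathfrak m)$ and $n'$ involves only affine roots negative on $\sigma$. The remaining factors satisfy the inequalities for $\tau$. Thus $n^{-1}g\in P_\tau(\mathfrak m)$. Uniqueness follows from $X_{\sigma\tau}\cap P_\tau=1$. ∎

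### The positive groups

Let $w$ be a word in letters $x_a(r)$ whose affine roots are all positive at $\xi$. Replacing each letter by $x_\alpha(rt^{a(\xi)})$ gives an element $\iota_\xi(w)\in\mathrm{St}(\mathcal O)$.

**Lemma 5.** *Suppose $w$ is trivial in $G(R[t^{\pm1}])$. Then $\iota_\xi(w)\in N$ is the same for all $\xi$ at which the roots of $w$ are positive.*

We denote this element by $\nu(w)$.

*Proof.* The admissible points $\xi$ form an open convex set. Choose a rational point $\xi_0$ in it, and an integer $d>0$ with $d\xi_0$ in the coroot lattice. For the roots of $w$, the numbers $n_a=d\,a(\xi_0)$ are positive integers.

Fix an admissible $\xi$, a coroot $\mu$, and $e>0$ with $a(\xi)\ge en_a$ for all these roots. Let $W(Y,X)$ be the word over $\mathcal O[Y,X^{\pm1}]$ with letters
$$x_\alpha\big(r\,t^{a(\xi)-en_a}\,Y^{n_a}X^{\alpha(\mu)}\big).$$

Over $R[t^{\mathbb R}][Y^{\pm1}]$, the word $W(Y,1)$ is obtained from $w$ by the substitution $t\mapsto t^{1-ed}Y^d$ and a torus conjugation. So it lies in $K_2(\mathcal O[Y])$. The element $W(Y,X)$ is its conjugate by the standard lift of $\mu(X)$ to the Steinberg group. By (I1), $W(Y,X)=W(Y,1)$ over $\mathcal O[Y,X^{\pm1}]$.

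Both words are trivial at $Y=0$. By Lemma 2(b), for large $m$,
$$W(X^mY,X)=W(X^mY,1)\quad\text{in }\mathrm{St}(\mathcal O[Y,X]).$$
Substitute $X=t^q$ and $Y=t^{e-mq}$, where $0\le q\le e/m$. This gives $\iota_{\xi+q\mu}(w)=\iota_\xi(w)$.

The same holds for $-\mu$. So $\iota_\xi(w)$ is locally constant, hence constant, on each admissible segment parallel to a coroot. Such segments connect the admissible set. ∎

Let $H_\sigma$ be the group generated by symbols $x_a(r)$, with $a>0$ on $\sigma$, subject to additivity and the commutator formulas for non-opposite gradients. Write $\bar w$ for the image of $w\in H_\sigma$ in $G(R[t^{\pm1}])$. Put
$$U_\sigma=(H_\sigma\times N)\big/\{(w,\nu(w)^{-1}):\bar w=1\}.$$

By (I1), this is a central extension of $\bar H_\sigma$ by $N$. For any $\xi\in\sigma$, it embeds in $G(R[t^{\pm1}])\times\mathrm{St}(\mathcal O)$ by $(w,n)\mapsto(\bar w,\iota_\xi(w)n)$. By Lemma 5, for $\sigma\le\tau$ we have an inclusion $U_\sigma\subset U_\tau$ that is the identity on $N$ and on generators. Applying $\theta_\xi$ shows, over both $R$ and $k$, that
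$$\bar H_\sigma\cap P_\sigma=1. \tag{2}$$

**Lemma 6.** *Suppose $\sigma$ is not a vertex and $a=\alpha+n$ vanishes on $\sigma$. Then $U_\sigma$ is generated by $N$ and those $x_b(R)$, with $b>0$ on $\sigma$, whose gradient is not $-\alpha$.*

*Proof.* Let $b$ be positive on $\sigma$, with gradient $\beta=-\alpha$. Its value on $\sigma$ is an integer $\ge1$. Choose $\xi\in\sigma$ at which every root nonconstant on $\sigma$ is irrational.

The nonconstant roots span $V^*$, because their span is nonzero and invariant under the Weyl group. So one of them spans with $\beta$ a plane of type $A_2$ or $B_2$. All roots of this plane other than $\pm\beta$ are irrational at $\xi$.

In this plane, choose $\delta$ as in (1) and an affine root $d$ with gradient $\delta$ such that $0<d(\xi)<1/j$. This is clearly possible if $j=1$. If $j=2$, the two candidates for $\delta$ have sum $\beta$, so one of them has fractional part below $1/2$ at $\xi$.

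Both $d$ and $b-jd$ are positive on $\sigma$. Formula (1) for $[x_d(1),x_{b-jd}(\pm r)]$ now expresses $x_b(r)$ as required. ∎

Consequently, conjugation by $(x_a(r),x_\alpha(r))$ preserves $U_\sigma$. We write it simply as conjugation by $x_a(r)$. It fixes $N$ and acts on the generators in Lemma 6 by the commutator formula.

Thus $x_a(r)$ acts on $U_\sigma$ for every non-vertex facet on which $a\ge0$, compatibly with inclusions. Together with (2), this gives
$$U_\tau(\mathfrak m)=U_\sigma(\mathfrak m)\rtimes X_{\sigma\tau}(\mathfrak m) \tag{3}$$
for non-vertex facets $\sigma\le\tau$.

### Transport

For a non-vertex facet $\sigma$, define the *chart*
$$Z_\sigma=U_\sigma(\mathfrak m)\times P_\sigma(\mathfrak m).$$
For $\sigma\le\tau$, Lemma 4 and (3) give a bijection
$$Z_\sigma\to Z_\tau,\qquad (u,np)\mapsto(un,p)\qquad(n\in X_{\sigma\tau}(\mathfrak m),\ p\in P_\tau(\mathfrak m)).$$
These bijections are transitive along chains $\sigma\le\tau\le\tau'$.

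The poset of non-vertex facets has the homotopy type of $V$ with its vertices removed. This space is simply connected because $\ell\ge3$. So transport has no monodromy, and **all the charts are identified with one set $Z$**. This is our counterpart of the Pure Braid Lemma.

The set $Z$ has a base point $z_0=(1,1)$ and a map $\pi:Z\to G(R[t^{\pm1}])$ given by $(u,p)\mapsto\bar up$. By (2), $N$ acts simply transitively on each nonempty fibre of $\pi$.

## 5. The action

All facets in this section are non-vertex facets. Let $R_2=\{(r,r')\in R\times R:r-r'\in\mathfrak m\}$. For an affine root $a$, choose $\sigma$ in its wall and define, on $Z_\sigma$,
$$y_a(r,r')(u,p)=\big(x_a(r)\,u\,x_a(-r),\ \ x_a(r)\,p\,x_a(-r')\big).$$

If $\sigma\le\tau$ both lie in the wall, then $x_a(r)$ normalizes $X_{\sigma\tau}(\mathfrak m)$. So the formula commutes with transport. The wall remains connected when its vertices are removed. Hence $y_a(r,r')$ is a well-defined permutation of $Z$. It commutes with $N$ and covers the map $g\mapsto x_a(r)gx_a(-r')$.

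**Proposition 7.** *The permutations $y_a$ define an action of $\mathrm{St}(R_2[t^{\pm1}])$ on $Z$.*

*Proof.* Additivity is clear. If $a$ and $b$ have independent gradients, their walls meet in dimension $\ell-2\ge1$. Choose $\sigma$ in the intersection. All roots $ia+i'b$ vanish on $\sigma$, so the commutator formula holds in the chart $Z_\sigma$.

Suppose $a$ and $b$ have the same gradient $\beta$. By (1) and the case just proved,
$$[y_d(1),y_e(v)]=y_b(\pm v)\,y',$$
where $d,e$ have gradients $\delta,\varepsilon$ and $y'$ corresponds to $x'$. The group $y_a(R_2)$ commutes with $y_d$ and $y'$. It also commutes with $y_e$, unless $\beta$ is short in a plane of type $B_2$. In that case $[y_a,y_e]$ lies in a root group with gradient $\beta+\varepsilon$, which commutes with both $y_d$ and $y_e$. In every case $y_a$ centralizes the displayed commutator, and hence $y_b$.

Put $y_\alpha(\sum r_nt^n)=\prod y_{\alpha+n}(r_n)$. The commutator formula for polynomials follows from the monomial relations, since these suffice to put any word in the roots of the relevant cone into normal form. ∎

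Let $\kappa$ be the action of $S$ on $Z$ obtained from the diagonal $R\to R_2$. It fixes $z_0$.

For $u\in U_\sigma(\mathfrak m)$, let $\lambda_\sigma(u)$ be left multiplication on the first factor of $Z_\sigma$. For $p\in P_\sigma(\mathfrak m)$, let $\rho_\sigma(p)$ be right multiplication on the second factor. These permutations of $Z$ are compatible with the inclusions for $\sigma\le\tau$.

We shall repeatedly use the following observation.

**Propagation.** Consider a convex subset of $V$ that is a union of facets and has dimension at least 2. Any two of its non-vertex facets are joined within it by a chain of incident non-vertex facets. For incident facets, the larger of the two groups $U(\mathfrak m)$ is generated by the smaller one and root elements. The same is true of the groups $P(\mathfrak m)$. So an identity between compatible homomorphisms on these groups holds throughout the subset once it holds on one facet and on all root elements.

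For $m\in\mathfrak m$ we have
$$y_a(m,0)=\lambda_\sigma(x_a(m))\ \text{ if }a>0\text{ on }\sigma,\qquad y_a(0,-m)=\rho_\sigma(x_a(m))\ \text{ if }a\le0\text{ on }\sigma. \tag{4}$$
The first identity follows from the transport formula when $\sigma$ has a non-vertex face in the wall. The second is the definition when $\sigma$ lies in the wall. Both extend along chains of facets.

**Lemma 8.** *Let $x=x_a(r)$ with $r\in R$.*

- (a) *If $a\ge0$ on $\sigma$, then $\kappa(x)\lambda_\sigma(u)\kappa(x)^{-1}=\lambda_\sigma(xux^{-1})$.*
- (b) *If $a\le0$ on $\sigma$, then $\kappa(x)\rho_\sigma(p)\kappa(x)^{-1}=\rho_\sigma(xpx^{-1})$.*

*Proof.* Both statements hold by definition on the wall of $a$. By propagation, it suffices to treat a root element $x_b(m)$.

If $a$ and $b$ have the same gradient, use (4) and Proposition 7. Otherwise consider the convex region $\{a\ge0,b>0\}$ in case (a), or $\{a\le0,b\le0\}$ in case (b). It contains $\sigma$ and a nonempty open part of the wall of $a$. Both sides of the identity are independent of the facet in this region, and they agree on the wall. ∎

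Let $M$ be the group of permutations generated by $N$ and the $\kappa(S)$-conjugates of all $y_a(m,0)$, $m\in\mathfrak m$. Define $M'$ in the same way from the $y_a(0,m)$.

**Lemma 9.** *$M$ commutes with every $\rho_\sigma(P_\sigma(\mathfrak m))$ and with $M'$.*

*Proof.* We have $R_2=R\ltimes(\mathfrak m\times0)$. By Lemma 1(b), $M$ is generated by $N$ and the elements
$$z=\kappa(x_{-\beta}(f))\,y_\beta(m,0)\,\kappa(x_{-\beta}(-f)),\qquad m\in\mathfrak m[t^{\pm1}],\ f\in R[t^{\pm1}].$$
The assertion is clear for $N$.

Suppose $\beta$ is sufficiently large on $\sigma$. Then $y_\beta(m,0)$ lies in $\lambda_\sigma(U_\sigma(\mathfrak m))$ by (4). Also $\kappa(x_{-\beta}(f))$ normalizes $\rho_\sigma(P_\sigma(\mathfrak m))$ by Lemma 8. So $z$ commutes with $\rho_\sigma(P_\sigma(\mathfrak m))$.

If $\alpha\ne\beta$, we can take $\alpha$ arbitrarily negative on such a facet. Hence $z$ commutes with every $y_\alpha(0,m')$ with $\alpha\ne\beta$.

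For $\alpha=\beta$, formula (1) reduces us to showing that $z$ commutes with
$$\kappa(x_\delta(1))\,y_\varepsilon(0,m')\,\kappa(x_\delta(-1)).$$
By Lemma 1(a), $\kappa(x_\delta(-1))\,z\,\kappa(x_\delta(1))$ is $z$ times a product of elements $y_\eta(m'',0)$, with $\eta$ on the same side of $\mathbb R\beta$ as $\delta$. The root $\varepsilon$ is on the other side. So all these factors commute with $y_\varepsilon(0,m')$, by the previous paragraph.

Propagation now gives the first assertion. The second follows because $\kappa(S)$ normalizes $M$. ∎

## 6. A central extension

Put $Q_\sigma=P_\sigma\cap E$. Vertices are again allowed as facets.

**Proposition 10.** *There is a central extension $1\to N\to\tilde E\to E\to1$, with splittings $j_\sigma:Q_\sigma\to\tilde E$ compatible with inclusions of facets. The map $S\to E$ lifts to a homomorphism $\psi:S\to\tilde E$ such that:*

- (i) *$\psi(x_a(r))=j_\sigma(x_a(r))$ whenever $a\le0$ on $\sigma$;*
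- (ii) *$\psi(w)=\nu(w)$ for every $w\in H_C$ with $\bar w=1$.*

*Proof.* **Step 1: the congruence subgroup.** Let $\Omega=E(\mathfrak m)$. Units of $k[t^{\pm1}]$ lift to units of $R[t^{\pm1}]$. So by (I3c), $K_2(R[t^{\pm1}])\to K_2(k[t^{\pm1}])$ is onto. It follows that $\Omega$ is the normal closure in $E$ of the groups $x_a(\mathfrak m)$.

Restrict $M$ and $M'$ to $\pi^{-1}(\Omega)$. They cover left and right multiplication by $\Omega$, and both contain $N$. So both are transitive. Since they commute, $M$ is simply transitive. We obtain a central extension
$$1\to N\to M\xrightarrow{\ \partial\ }\Omega\to1.$$

The group $S$ acts on $M$ through $\kappa$. By (I1) for $R_2[t^{\pm1}]$, this action factors through $E$.

For $g\in M$, the element $\partial g$ acts on $M$ as conjugation by $g$. By equivariance, it suffices to check this for $g=y_a(m,0)$. There it follows from $\kappa(x_a(m))=y_a(m,0)\,y_a(0,m)$ and Lemma 9.

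**Step 2: splittings over $Q_\sigma(\mathfrak m)$.** For non-vertex $\sigma$ and $p\in Q_\sigma(\mathfrak m)$, define $j_\sigma(p)\in M$ by
$$j_\sigma(p)z_0=\rho_\sigma(p)z_0 .$$
By Lemma 9, $j_\sigma$ is a homomorphism. These maps split $\partial$ and are compatible with inclusions. Since $\kappa(S)$ fixes $z_0$, formula (4) gives $j_\sigma(x_a(m))=y_a(m,0)$.

Now let $v$ be a vertex. For $\sigma>v$, lift $X_{v\sigma}(\mathfrak m)$ to a subgroup $\tilde X_{v\sigma}\subset M$ by $x_a(m)\mapsto y_a(m,0)$. By Lemma 4, the set
$$\tilde X_{v\sigma}\cdot j_\sigma(Q_\sigma(\mathfrak m))$$
maps bijectively onto $Q_v(\mathfrak m)$.

If $v<\sigma\le\tau$, then $X_{v\tau}(\mathfrak m)=X_{v\sigma}(\mathfrak m)X_{\sigma\tau}(\mathfrak m)$. So the sets for $\sigma$ and $\tau$ coincide. The link of $v$ is connected, so the set is independent of $\sigma$.

It is therefore stable under right multiplication by every $j_\sigma(Q_\sigma(\mathfrak m))$ with $\sigma>v$. It contains $1$ and lies in the group these subgroups generate. Hence it equals that group, and it defines a compatible splitting $j_v$.

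**Step 3: each $j_\sigma$ is $Q_\sigma$-equivariant.** Equivariance under $Q_\sigma(\mathfrak m)$ follows from Step 1. By Lemma 4, it remains to consider $T(R)$ and the $x_a(r)$ with $a\le0$ on $\sigma$.

Suppose first that $\sigma$ is not a vertex. For $x_a(r)$, use Lemma 8(b). The group $T(R)$ is generated by the elements $\alpha^\vee(u)$, $u\in R^\times$. Such an element is a word in $x_{\pm\alpha}(R)$, so equivariance holds for facets in the wall $\alpha=0$. It holds on all root elements by the usual conjugation formula in $\mathrm{St}(R_2[t^{\pm1}])$. Propagation, which applies equally to the groups $Q_\sigma(\mathfrak m)$, finishes this case.

For a vertex $v$, equivariance under $T(R)$ follows at once. Let $a(v)\le0$, and choose $\sigma>v$ on which $a\le0$. The group $Q_v(\mathfrak m)$ is generated by $Q_\sigma(\mathfrak m)$ and elements $x_b(m)$ with $b(v)=0$. For each such $b$ there is a facet $\tau>v$ on which $a,b\le0$. So equivariance under $x_a(r)$ follows from the non-vertex case.

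**Step 4: amalgamation.** For $\sigma\le C$, put
$$E_\sigma=(M\rtimes Q_\sigma)\big/\{(j_\sigma(p)^{-1},p):p\in Q_\sigma(\mathfrak m)\}.$$
The subgroup being factored out is normal, by Steps 1 and 3. We obtain compatible extensions
$$1\to M\to E_\sigma\to P_\sigma(k)\to1,$$
where $P_\sigma(k)$ is the stabilizer in (I3a). Let $\tilde E=\operatorname{colim}_{\sigma\le C}E_\sigma$.

Consider the map
$$\operatorname{hocolim}BE_\sigma\to\operatorname{hocolim}BP_\sigma(k).$$
All the fibrations in this diagram have fibre $BM$, and the transition maps induce the identity on $M$. By Puppe's theorem [P], the displayed map has homotopy fibre $BM$.

Its target is the Borel construction for the action on the contractible building, so it is $BG(k[t^{\pm1}])$. Its source has fundamental group $\tilde E$, by van Kampen's theorem. Since the target has trivial $\pi_2$, the sequence
$$1\to M\to\tilde E\to G(k[t^{\pm1}])\to1$$
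is exact.

The maps $\partial$ and $Q_\sigma\subset E$ induce $\tilde E\to E$. Comparing with $1\to\Omega\to E\to G(k[t^{\pm1}])\to1$ shows that this map is onto with kernel $N$. Conjugation in $\tilde E$ induces the given action of $E$ on $M$. In particular, $N$ is central. The maps $Q_\sigma\to E_\sigma$ extend $j_\sigma$ to $Q_\sigma$, for $\sigma\le C$.

**Step 5: the other facets.** The subgroup of $E$ generated by the elements $w_a=x_a(1)x_{-a}(-1)x_a(1)$ acts on $V$ through the affine Weyl group. Each element $n$ of it satisfies $nQ_\sigma n^{-1}=Q_{n\sigma}$. If $n$ fixes $\xi$, then $\theta_\xi(n)\in G(R)$, so $n\in P_\xi$.

Every facet is conjugate to a unique face of $C$. Conjugating $j_\sigma$ by lifts of the elements $n$ therefore gives well-defined compatible splittings for all facets.

The set $\{\xi:g\in P_\xi\}$ is convex, so $j_\sigma(g)$ does not depend on $\sigma$. Define $\psi(x_\alpha(f))$ to be this common value for $g=x_\alpha(f)$. If $\alpha\ne-\beta$, there are facets on which both roots are arbitrarily negative. Hence each Steinberg relation takes place in a single $Q_\sigma$. So $\psi$ is a homomorphism, and it satisfies (i).

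**Step 6: proof of (ii).** For $m\in\mathfrak m$ we have $\psi(x_a(m))=y_a(m,0)$. This holds by construction if $a<0$ on $C$. For the other roots it follows by conjugating with $w_a$.

Let $w\in H_C$ with $\bar w=1$. By (I3b), in $H_C$ we can write
$$w=\prod_i u_i\,x_{a_i}(m_i)\,u_i^{-1},$$
with $u_i\in H_C$, $m_i\in\mathfrak m$ and $a_i>0$ on $C$. By (4) and Lemma 8(a),
$$\psi(w)=\prod_i\kappa(u_i)\,y_{a_i}(m_i,0)\,\kappa(u_i)^{-1}=\lambda_C(w)=\nu(w).\qquad∎$$

## 7. Proofs of the main results

**Proposition 11.** *Let $R$ be a ring and $g\in K_2(R[t])$. Assume one of the following:*

- (a) *the image of $g$ in $K_2(R[t^{\pm1}])$ comes from $K_2(R[s])$;*
- (b) *$R$ is a field or a Dedekind domain.*

*Then $g(1)=g(0)$.*

*Proof.* We may assume $g(0)=1$. It suffices to show that $g(t^n)=1$ for some $n\ge1$.

We may also assume that $R$ is local. Indeed, $\mathrm{St}$ commutes with filtered colimits and $\operatorname{Spec}R$ is quasi-compact. So if suitable exponents exist locally, one exponent works at all maximal ideals, and Lemma 2(c) applies.

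By Lemma 1(b),(c), the element $g(t^3)$ is represented by a word $w$ in letters $x_\alpha(rt^i)$ with $i\ge1$. Its affine roots are positive both at $0$ and on $C$. By Proposition 10(ii),
$$\psi(g(t^3))=\nu(w)=\iota_0(w),$$
and this is the image of $g(t^3)$ in $K_2(\mathcal O)$. We claim that it is trivial.

In case (a), Proposition 10(i) for the vertex $0$ shows that $\psi$ on $\mathrm{St}(R[s])$ factors through $E(R[s])$. So $\psi$ kills the image of $K_2(R[s])$, which contains $g(t^3)$.

In case (b), $R$ is a field or a discrete valuation ring. Let $F$ be its fraction field. Then $E$ acts on the building of $G(F[t^{\pm1}])$, and the stabilizer of $\sigma$ is $Q_\sigma$.

The chambers containing a given panel of $C$ form a copy of $\mathbb P^1(F)$, on which the corresponding group $\mathrm{SL}_2(R)$ is transitive. So $E$ is transitive on chambers, and $\bar C$ is a strict fundamental domain. The building is simply connected, so $E=\operatorname{colim}_{\sigma\le C}Q_\sigma$.

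The $j_\sigma$ therefore combine to a splitting $E\to\tilde E$. Since $S$ is perfect, the map $S\to E$ has only one lift to $\tilde E$. So $\psi$ factors through this splitting and kills $K_2(R[t^{\pm1}])$. This proves the claim.

Thus $g(t^3)$ is trivial over $\mathcal O$. It is then trivial over $R[\Gamma]$ for some finitely generated submonoid $\Gamma\subset\mathbb R_{\ge0}$ containing $1$. By rational approximation, there is an additive map $\Gamma\to\mathbb Z_{\ge0}$ sending $1$ to some $n>0$. Hence $g(t^{3n})=1$. ∎

### Proof of Theorem A

(1) The common matrix of $g^+$ and $g^-$ lies in $G(R[t])\cap G(R[s])=G(R)$. After dividing by $g^+(1)=g^-(1)$, we may assume that both elements lie in $K_2$ and are trivial at $t=1$.

Let $R'=R[u]$, and put
$$p=t(t+u-1)=t^2h,\qquad h=1+(u-1)s.$$
The elements $g^+(p)\in\mathrm{St}(R'[t^{\pm1}])$ and $g^-|_{s\mapsto s^2/h}\in\mathrm{St}(R'[s]_h)$ agree over $R'[t^{\pm1}]_h$.

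Since $s$ is invertible modulo $h$, Lemma 3 applies to $R'[s]\subset R'[t^{\pm1}]$. So the image of $g^+(p)$ comes from $\mathrm{St}(R'[s])$, necessarily from $K_2(R'[s])$.

We have $p(1)=u$ and $p(0)=0$. Proposition 11 gives $g^+(u)=g^+(0)$. Thus $g^+$ is constant, and hence trivial. By symmetry, so is $g^-$.

(2) Write $f=t^dh$, with $h\in R[s]$ and $h(0)=1$. Let $g$ lie in the kernel. By Lemma 3, some $g^-\in\mathrm{St}(R[s])$ agrees with $g$ over $R[t^{\pm1}]$ and is trivial over $R[s]_h$. By (1), $g$ and $g^-$ are the same constant. Evaluation at $s=0$ factors through $R[s]_h$, so this constant is trivial. ∎

### Proof of Theorem B

Let $D$ be a field or a Dedekind domain.

**Polynomial rings.** The localization $D\langle u\rangle$ of $D[u]$ at the monic polynomials is again a field or a Dedekind domain [L, Chapter IV, §1].

For $g\in K_2(D[t])$, apply Proposition 11(b) to $g(ut)$ over $D\langle u\rangle$. It gives $g(u)=g(0)$ in $K_2(D\langle u\rangle)$. By Theorem A(2), $g$ is constant.

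Now let $g\in K_2(D[t_1,\dots,t_n])$. By induction on $n$, we have $g=g(0,\dots,0,t_n)$ over $D\langle t_n\rangle[t_1,\dots,t_{n-1}]$. By Theorem A(2), this equality holds over $D[t_1,\dots,t_n]$. So $g$ is constant.

**Their localizations.** Let $B$ be a polynomial ring over $D$, let $0\ne h\in B$, and let $g\in NK(B_h)$. By Lemma 2(a), some $g(h^nt)$ comes from $NK(B)=1$. Since $h$ is a unit in $B_h$, we get $g=1$. By passage to colimits, $NK$ vanishes on every localization of $B$.

**Local rings of smooth algebras.** We follow Lindel's method [Li]. Let $A$ be the local ring of a smooth $D$-scheme at a point $x$. We prove $NK(A)=1$ by induction on $\dim A$, for all $D$ simultaneously.

Localize $D$ so that $x$ lies over its closed point, with residue field $k$. Choose étale coordinates near $x$. Some of them, say $t_1,\dots,t_e$, give a transcendence basis of $k(x)/k$. Replace $D$ by the localization of $D[t_1,\dots,t_e]$ at the generic point of its closed fibre. Now $D$ is a field or a discrete valuation ring, and $k(x)/k$ is finite.

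Let $d$ be the relative dimension. If $d=0$, then $A$ is a field or a discrete valuation ring, and we are done. If $d>0$, there is a map to $\mathbb A^d_D$ that is étale at $x$ with trivial residue field extension. It suffices to construct it on the closed fibre and lift its coordinates:

- If $k$ is infinite, take a general linear projection. It is étale at the finitely many geometric points above $x$ and separates them.
- If $k$ is finite, choose $f_1$ whose value generates $k(x)$, with minimal polynomial $P$. Adding a local parameter if necessary, arrange that $P(f_1)\notin\mathfrak m_x^2$. Extend to a regular system of parameters $P(f_1),f_2,\dots,f_d$, and use $(f_1,\dots,f_d)$.

Let $B$ be the local ring of $\mathbb A^d_D$ at the image of $x$. By the local structure of étale maps,
$$A=(B[X]/(F))_{(\mathfrak m_B,X)},\qquad h:=F(0)\in\mathfrak m_B,\quad F'(0)\in B^\times.$$
Hence $A/hA=B/hB$. If $h=0$, then $A=B$ and we are done.

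Otherwise $h$ is a nonzerodivisor in both rings. The local rings of $A_h$ have smaller dimension than $A$. So $NK(A_h)=1$, by induction and Lemma 2(c). Lemma 3 for $B[t]\to A[t]$ then shows that every $g\in NK(A)$ comes from $K_2(B[t])=K_2(B)$. Thus $g=1$.

**Conclusion.** By Lemma 2(c), $NK$ vanishes on smooth $D$-algebras. It therefore vanishes on their filtered colimits, and on any ring whose local rings are such colimits.

By Popescu's theorem [Sw], an unramified regular local ring is a filtered colimit of smooth algebras over a prime field or over $\mathbb Z_{(p)}$. Being locally such a colimit is preserved by adjoining a variable. Induction on $n$ completes the proof. ∎

### Proof of Corollary C

(1) Let $D$ be $\mathbb Z$ or $\mathbb F_q$, and let $A=D[t_1,\dots,t_n]$. Then $G(A)=E(A)$ by [Sta, Theorem 1.1]. So Theorem B gives $G(A)=\mathrm{St}(A)/K_2(D)$.

It is classical that $K_2(\mathbb F_q)=1$ (Steinberg) and that $K_2(\mathbb Z)$ is cyclic [B]. In rank at least 3, the Steinberg group of a finitely generated ring is finitely presented [A, Theorems 1.1 and 1.4, building on work of Splitthoff].

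(2) It is proved in [LSV2, §2] that this injectivity holds for any group-valued functor with three properties. The functor must commute with filtered colimits, which $K_2$ does. It must satisfy weak affine Nisnevich excision for domains, which follows from Lemma 3 with $u=1$. It must satisfy $\mathbb P^1$-gluing for domains, which follows from Theorem A(1). ∎
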